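# Lyapunov spectrum and invariant manifolds for Itô equations without a stochastic flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Infinite-dimensional Itô equations often have no version that is continuous in the initial condition, so the theory of random dynamical systems does not apply to them. We prove a multiplicative ergodic theorem and local stable and unstable manifold theorems that require only moment bounds. They apply to functional differential equations with arbitrary bounded delay in the noise, to parabolic equations with nonlinear infinite-dimensional noise, and to the 2D Navier–Stokes equations with multiplicative noise. For linear functional and parabolic equations, every initial condition has an exact deterministic growth rate.

## 1. The problem and previous results

The infinite-dimensional Oseledets and stable manifold theorems [Ru, LL, GQ] require a cocycle of continuous maps. Itô equations need not provide one [Sk]. Mohammed [Mo] showed that $du(t)=u(t-1)\,dW$ has no continuous flow.

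Parabolic smoothing does not remove the obstruction. On $\mathbb T^2$, with real Fourier basis $(e_k)$, consider
$$du=\Delta u\,dt+e_0\sum_{k\ne0}\langle u,e_k\rangle\,dW_k .$$
The data $u(0)=e_k$ give independent Gaussian variables $\langle u(1),e_0\rangle$ with variances of order $|k|^{-2}$. Their squares have infinite sum a.s., so the solution operator has no bounded version on $L^2$.

**Do general Itô equations nevertheless have a Lyapunov spectrum and almost sure invariant manifolds?** The best results known to me are the following.

* **Delay equations.** Mohammed and Scheutzow [MS1, MS2] treat equations that have a flow. Scheutzow [Sc] proved that $du(t)=u(t-1)\,dW$ has an exact deterministic growth rate, and proposed an extension to a large class of multidimensional functional equations. Ghani Varzaneh, Riedel and Scheutzow [GRS, GR1] obtained the spectrum and the manifolds for finitely many discrete delays, using rough paths. In [GRS] they suggest treating SPDEs without a flow in the same spirit.
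* **SPDEs.** The spectrum and manifolds are known when a flow can first be constructed. This includes additive and special linear noise [DLS, MZZ], rough-path drivers [GR2], and, most recently, scalar heat equations with nonlinear noise treated by regularity structures [Gh]. See [GP] for existence and nonexistence of linear flows.
* **Without a flow.** Mean-square invariant manifolds are available [LZH], but they describe moments rather than almost sure growth.

We answer the question positively for the four classes in Theorem 4, with no flow, rough-path lift or commutativity assumption.

The key idea comes from [GRS, GR1]: *let the state space depend on the past noise, so that the equation becomes a true cocycle*. We replace their controlled paths by states generated by a history of finitely many modes. That high modes are determined by such a history is familiar from [EMS, KS]. The Oseledets theorem applies to the histories, and we transfer its conclusions back. The nonlinear results need further arguments, because no nonlinear cocycle is available.

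## 2. Results

Let $X$ be a separable real Banach space. Let $(Y_n,\xi_n)_{n\in\mathbb Z}$ be a stationary ergodic process with Polish state space, realized on its path space with shift $\theta$. Let $\mathcal F_n$ be its completed natural filtration. Assume that **$\xi_{n+1}$ is independent of $\mathcal F_n$**. In applications, $Y$ is a stationary solution and $\xi_{n+1}$ is the noise on $[n,n+1]$.

Write $L^p$ for the $p$-integrable $X$-valued functions of $\xi_1$. The hypotheses below are required for every integer $p\ge1$, with functions $K_p\ge1$ satisfying $\mathbb E\log K_p(Y_0)<\infty$. All maps are measurable in $y$.

* **(H1)** $A(y):X\to L^p$ is linear and $\|A(y)x\|_{L^p}\le K_p(y)|x|$.
* **(H2)** For each $\varepsilon>0$ there is a bounded finite-rank operator $P$ on $X$ with $\|(1-P)A(y)x\|_{L^p}\le\varepsilon K_p(y)|x|$ for all $x,y$.
* **(H3)** $F(y,\cdot):X\to L^p$ is $C^\infty$, with $F(y,0)=0$, $DF(y,0)=A(y)$ and $\sup_x\|D^jF(y,x)\|\le K_p(y)$ for $1\le j\le p$.

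Let $\mathcal X_n$ be the space of $\mathcal F_n$-measurable random vectors in $X$. Substituting $Y_n$ and $\xi_{n+1}$ into jointly measurable versions gives maps $A_n,F_n:\mathcal X_n\to\mathcal X_{n+1}$. By independence, they do not depend on the versions and satisfy the bounds above conditionally on $\mathcal F_n$. In particular, they are continuous in probability. Put
$$\Phi_{n,k}=A_{n-1}\cdots A_k,\qquad F_{n,k}=F_{n-1}\circ\cdots\circ F_k .$$

An *adapted subspace* is a random subspace of constant finite dimension with a basis in $\mathcal X_0$. On such a subspace, $\Phi_{n,0}$ extends from the basis to a true random linear map. It can then also be applied to vectors that depend on the future.

A finite positive variable $M$ is *tempered* if $\log^+M\circ\theta^n=o(|n|)$ a.s.

**Theorem 1 (multiplicative ergodic theorem).** Assume (H1) and (H2). There are real numbers $\lambda_1>\lambda_2>\cdots$, forming a sequence that is finite (possibly empty) or tends to $-\infty$. Set $\lambda_0=\infty$, and set $\lambda_{l+1}=-\infty$ if the sequence has length $l$. There are adapted subspaces $\{0\}=U^0\subsetneq U^1\subsetneq\cdots$ of dimensions $d_i$, and linear maps $\pi^i$ from $\mathcal X_0$ to random vectors in $U^i$, such that:

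1. $A_0$ maps $U^i$ bijectively onto $U^i\circ\theta$. This finite-dimensional cocycle has exponents $\lambda_j$, $1\le j\le i$, with multiplicities $d_j-d_{j-1}$.
2. For $a>\lambda_{i+1}$ and $p\ge1$ there is a tempered $M$ such that every $x\in\mathcal X_0$ satisfies
$$|\pi^ix|+\sup_{n\ge0}e^{-an}|\Phi_{n,0}x-\Phi_{n,0}\pi^ix|\le M\zeta|x|\tag{1}$$
for some $\zeta=\zeta(x)\ge0$ with $\mathbb E\zeta^p\le1$.
3. For every $x\in\mathcal X_0$, a.s., $\lim_n\frac1n\log|\Phi_{n,0}x|=\lambda_i$, where $i$ is the first index with $\pi^ix\neq0$. The limit is $-\infty$ if there is no such index.
4. Some deterministic $d_i$-dimensional subspace is a.s. mapped onto $U^i$ by $\pi^i$.

These objects are unique.

On an adapted subspace, $F_{n,0}$ has a smooth version (Lemma 6). The next theorem refers to that version.

**Theorem 2 (stable manifolds).** Assume (H1)–(H3), and let $\lambda_{i+1}<a<\min(\lambda_i,0)$. Let $V$ be an adapted subspace with $\pi^iV=U^i$. There is a random $\delta>0$ such that a.s.
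$$W^s=\{z\in V:\ |F_{n,0}(z)|\le\delta e^{an}\text{ for all }n\ge0\}$$
is, near $0$, a $C^1$ submanifold of $V$ of codimension $d_i$, tangent at $0$ to $\ker(\pi^i|V)$. On $W^s$ we have $|F_{n,0}(z)-F_{n,0}(z')|\le C(\omega)e^{an}|z-z'|$.

If $\lambda_1<a<0$, then for every $\varepsilon>0$,
$$\lim_{\rho\to0}\ \inf_{x\in X,\ |x|\le\rho}\mathbb P\big(|F_{n,0}(x)|\le\varepsilon e^{an}\text{ for all }n\ge0\big)=1.\tag{2}$$

We work on subspaces $V$ because $F_{n,0}$ may have no continuous version on $X$. By Theorem 1(4), any finite set of initial conditions lies in an admissible deterministic $V$.

From now on, a time subscript on a stationary object denotes its shift. For example, $\Theta_k=\Theta\circ\theta^k$.

**Theorem 3 (unstable manifold).** Assume (H1)–(H3) and $\lambda_i>0\ge\lambda_{i+1}$ with $i\ge1$. There are:

* radii $r\ge r'>0$ with tempered reciprocals;
* an $\mathcal F_0$-measurable $C^2$ embedding $\Theta:\{u\in\mathbb R^{d_i}:|u|<r\}\to X$ with $\Theta(0)=0$, whose image $W^u$ is tangent to $U^i$ at $0$;
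* an $\mathcal F_1$-measurable polynomial map $f$ of $\mathbb R^{d_i}$ with $f(0)=0$ and $Df(0)$ invertible.

They have the following properties.

1. For every $\mathcal F_0$-measurable $u$, we have $F_0(\Theta_0(u))=\Theta_1(f_0(u))$ a.s. on $\{|u|<r'\}$.
2. Every $u_0$ with $|u_0|<r$ has a backward orbit, $f_k(u_k)=u_{k+1}$, along which $u_k$ and $\Theta_k(u_k)$ tend to $0$ exponentially as $k\to-\infty$.
3. Conversely, let $y_k\in\mathcal X_k$ satisfy $y_{k+1}=F_k(y_k)$ for $k<0$. A.s. on the event that $y_k\to0$ exponentially, $y_k\in W^u_k$ for all sufficiently negative $k$.

Call a coefficient *smooth* if it is $C^\infty$ and all its derivatives of positive order are bounded. Bounded linear maps are smooth. Below, HS means Hilbert–Schmidt, and $W$ is cylindrical on $\ell^2$ except in (c).

**Theorem 4 (equations).** Consider any of the following Itô equations with smooth coefficients.

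* **(a)** $du(t)=b(u_t)\,dt+\sigma(u_t)\,dW$, where $u_t=u(t+\cdot)\in X=C([-1,0];\mathbb R^m)$, $b:X\to\mathbb R^m$ and $\sigma:X\to\mathrm{HS}(\ell^2,\mathbb R^m)$.
* **(b)** $du=(\mathsf Au+b(u))\,dt+\sigma(u)\,dW$ in a Hilbert space $X$, where $\mathsf A$ generates a $C_0$-semigroup that is compact for $t>0$, $b:X\to X$ and $\sigma:X\to\mathrm{HS}(\ell^2,X)$.
* **(c)** The system $\partial_tu=\Delta u+b(u)+\sigma(u)\dot W$ in $X=C(\mathbb T^k;\mathbb R^m)$, with coefficients acting pointwise. The noise is white in time, and either has bounded continuous spatial covariance or is space-time white with $k=1$.
* **(d)** The Navier–Stokes equation in vorticity form, $du=(\nu\Delta u-\mathcal Ku\cdot\nabla u+g_0)\,dt+\sigma(u)\,dW$, in the mean-zero space $X=L^2_0(\mathbb T^2)$. Here $\nu>0$, $g_0\in X$, $\mathcal K$ is the Biot–Savart operator, and $\sigma:X\to\mathrm{HS}(\ell^2,X)$ is also bounded.

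Let $\varphi(x)$ be the state at time $1$ started from $x$, and let $\mu$ be any ergodic invariant measure of the time-one Markov chain. Then Theorems 1–3 hold along the stationary solution with law $\mu$, with $A(y)=D\varphi(y)$ and with $F(y,x)=\varphi(y+x)-\varphi(y)$ for $|x|\le1$.

The last result is an analogue of the Furstenberg–Kifer theorem [FK], and gives the extension proposed in [Sc].

**Theorem 5 (linear equations).** In (a) or (b), let $b,\sigma$ be linear and take $\mu=\delta_0$. For every $x\in X$, the state $u(t)\in X$ started from $x$ satisfies
$$\lim_{t\to\infty}t^{-1}\log|u(t)|=\lambda(x)\quad\text{a.s.},$$
where $\lambda(x)\in\{\lambda_1,\lambda_2,\dots\}\cup\{-\infty\}$ is deterministic. For $i\ge1$, the set $\{x:\lambda(x)\le\lambda_{i+1}\}$ is a proper closed subspace, invariant under the equation. Hence, if the only closed invariant subspaces are $0$ and $X$, then $\lambda(x)=\lambda_1$ for all $x\ne0$.

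The method uses independence of the noise increments. It does not cover the fractional noises accessible by rough paths.

## 3. Conventions

The letter $M\ge1$ denotes a tempered variable, which may change from line to line. The letter $\zeta\ge0$ denotes a variable with $\mathbb E\zeta^p\le1$, where $p=1$ unless a value has been fixed. Each $\zeta$ may depend on the vectors and times in the estimate. We use four standard facts.

**(T1)** Variables with integrable $\log^+$ are tempered. So are sums and products of tempered variables, and $\sup_ne^{-\eta|n|}M_n$ for $\eta>0$.

**(T2)** If $1\le Z<\infty$ and $Z\le H\cdot Z\circ\theta$ with $\log^+H\in L^1$, then $Z$ is tempered. Indeed, the Birkhoff averages of $\log Z-\log Z\circ\theta$ converge a.s., and they converge to $0$ in probability. This applies to $Z=\sup_{n\ge0}e^{-an}\|L_{n,0}\|$, whenever finite, for a cocycle with $\log^+\|L\|\in L^1$.

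**(T3)** Any sequence $\zeta_n$ satisfies $\zeta_n\le Me^{\eta|n|}$, because $\sum_ne^{-\eta|n|}\zeta_n$ is integrable.

**(T4)** Let $B$ be an invertible finite-dimensional cocycle with $\log^+\|B\|\in L^1$ and all exponents greater than $b$. Then $\log|\det B|$ is integrable, and hence so is $\log^+\|B^{-1}\|$. By (T2), $\|B_{n,0}^{-1}\|\le Me^{-bn}$.

An adapted $d$-dimensional subspace $U$ has a *frame*. This is a pair of $\mathcal F_0$-measurable linear maps $I:\mathbb R^d\to U$ and $\ell:X\to\mathbb R^d$ with $\ell I=1$ and norms at most $C(d)$. It is obtained from Auerbach's lemma by approximation from countable dense sets. Using a frame, (H1) gives $\|A_0|U\|\le CK_1(Y_0)\zeta$. Thus $\log^+\|A_0|U\|\in L^1$.

## 4. Proof of Theorem 1

We use the following form of the known multiplicative ergodic theorem [LL, GQ].

> Let $L$ be a strongly measurable cocycle of injective bounded operators on a separable Hilbert space $\mathcal H$ over $\theta$. Suppose $\log^+\|L\|\in L^1$, and the exponential growth rate of the measure of noncompactness of $L_{n,0}$ is at most $\kappa^*$. For all $a>\kappa^*$ outside a countable set, there is a measurable splitting $\mathcal H=\hat U\oplus\hat S$ with tempered projections. The space $\hat U$ has constant finite dimension, $L\hat U=\hat U_1$ and $L\hat S\subset\hat S_1$. All exponents on $\hat U$ exceed $a$, and $\limsup\frac1n\log\|L_{n,0}|\hat S\|<a$.

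**Step 1: a noise-dependent state space.** Fix $p$ and $\varepsilon$, and take $P$ from (H2). Put $Q=1-P$ and
$$\kappa_n=2\varepsilon K_p(Y_n),\qquad \varrho_n=\kappa_0\cdots\kappa_{n-1},\qquad\kappa^*=\mathbb E\log\kappa_0 .$$
Then $\kappa^*\to-\infty$ as $\varepsilon\to0$.

Give $R=\operatorname{ran}P$ a Euclidean norm. Let $\mathcal H=\ell^2(\mathbb N_0;R)$, and let $\iota:R\to\mathcal H$ be the inclusion as the zeroth coordinate. Since $R$ is finite-dimensional,
$$T^k=(\kappa_{-1}^{-1}QA_{-1})\cdots(\kappa_{-k}^{-1}QA_{-k})|_R$$
is a true $\mathcal F_0$-measurable operator $R\to X$, with $T^0$ the inclusion. By (H2), $\mathbb E\|T^k\|\le C2^{-k}$. For $u=(u^0,u^1,\dots)\in\mathcal H$ define
$$Ju=\sum_kT^ku^k,\qquad\tilde Ju=\sum_k(A_0T^k)u^k,\qquad Lu=(P\tilde Ju,\ \kappa_0u^0,\ \kappa_0u^1,\dots).$$

Both $\|J\|$ and $\|\tilde J\|/K_p(Y_0)$ are integrable. The operator $J$ is $\mathcal F_0$-measurable and $L$ is $\mathcal F_1$-measurable. Since $QA_0T^k=\kappa_0\,T^{k+1}\circ\theta$, every $\mathcal F_0$-measurable $u$ satisfies
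$$A_0Ju=\tilde Ju=J_1Lu.\tag{3}$$

The operator $L$ is injective and $\log^+\|L\|\in L^1$. Moreover, $L_{n,0}$ is $\varrho_n$ times an isometry, plus a finite-rank operator. The quoted theorem therefore applies.

Fix an admissible $a>\kappa^*$, and let $\hat\Pi$ be the projection onto $\hat U$. By (T2) and (T4), for some $a'\in(\kappa^*,a)$,
$$\|L_{n,0}|\hat S\|\le Me^{a'n},\qquad\|(L_{n,0}|\hat U)^{-1}\|\le Me^{-a'n}.\tag{4}$$

**Step 2: the fast space descends to $X$.** There is a deterministic subspace $E$ that is a.s. complementary to $\hat S$: take the span of independent nondegenerate Gaussian vectors and use Fubini's theorem. The spectral gap implies that the distance between the subspaces $L_{n,0}E$ and $\hat U_n$ tends to $0$. Hence $L_{0,-n}E\to\hat U$ in probability, and $\hat U$ is $\mathcal F_0$-measurable.

Let $u\in\hat U\cap\ker J$ be $\mathcal F_0$-measurable. By (3), $\tilde J_nL_{n,0}u=0$ for all $n$, so $|L_{n,0}u|=\varrho_n|u|$. Since $\kappa^*<a$, this forces $u=0$.

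Thus $J$ is injective on $\hat U$. The space $U=J\hat U$ is adapted, and $J$ conjugates $L|\hat U$ to $A_0|U$. Furthermore,
$$\|(J|\hat U)^{-1}\|\le\|(L|\hat U)^{-1}\|\,\|A_0|U\|\,\|(J_1|\hat U_1)^{-1}\|.$$
By (T2) and (T4), $\|(J|\hat U)^{-1}\|$ is tempered. So the two cocycles have the same exponents.

**Step 3: arbitrary initial data.** For $x\in\mathcal X_0$ put
$$w_0=x,\qquad w_{n+1}=QA_nw_n,\qquad g_{n+1}=\iota PA_nw_n,\qquad u_n=\sum_{k=1}^nL_{n,k}g_k .$$
These sequences are adapted. Induction using (3) gives
$$\Phi_{n,0}x=w_n+J_nu_n .$$
By (H1) and (H2), $|w_n|/(\varrho_n|x|)$ and $|g_n|/(\varrho_n|x|)$ have $L^p(\Omega)$ norms at most $C2^{-n}$. Summing over $n$, we get
$$|w_n|+|g_n|\le C\zeta\varrho_n|x|$$
with a single $\zeta$ for all $n$.

Define
$$\hat u=\sum_{k\ge1}(L_{k,0}|\hat U)^{-1}\hat\Pi_kg_k,\qquad\pi x=J\hat u .$$
Then
$$u_n-L_{n,0}\hat u=\sum_{k\le n}L_{n,k}(1-\hat\Pi_k)g_k-\sum_{k>n}(L_{k,n}|\hat U_n)^{-1}\hat\Pi_kg_k .$$
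By (4), its norm is at most
$$\zeta|x|M_ne^{a'n}\sum_kM_ke^{-a'k}\varrho_k .$$
Since $a'>\kappa^*$, the last sum is finite and tempered by (T1) and (T2). The case $n=0$ shows that the series for $\hat u$ converges, and bounds it.

Apply $J_n$, and use $M_n\|J_n\|\le Me^{(a-a')n}$ and $J_nL_{n,0}\hat u=\Phi_{n,0}\pi x$. This proves (1) for $(U,\pi)$, with the chosen $a$ and $p$.

**Step 4: independence of the choices.** Call $(U,\pi)$ a *splitting at level $a$* if:

* $U$ is adapted, and $A_0:U\to U_1$ is bijective with all exponents greater than $a$;
* for each $x\in\mathcal X_0$, we have $\pi x\in U$ and $\limsup\frac1n\log|\Phi_{n,0}x-\Phi_{n,0}\pi x|\le a$.

Given $U$, the second property determines $\pi x$. So $\pi$ is linear over $\mathcal F_0$-measurable scalars and fixes $U$.

Let $(U',\pi')$ be a splitting at a level $c\ge a$. Apply the second property of $(U,\pi)$ to a basis of $U'$. Since all exponents on $U'$ exceed $a$,
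$$\sup\{\operatorname{dist}(v,U_n):v\in U'_n,\ |v|=1\}\to0\quad\text{a.s.}$$
This sequence is stationary, so it vanishes. Hence $U'\subset U$.

The map $\pi'|U$ is a projection onto $U'$ whose kernel grows at rate at most $c$. So $U'$ carries exactly the exponents of $U$ that exceed $c$, with their multiplicities.

Splittings exist at arbitrarily negative levels. Their exponents therefore form a single sequence $(\lambda_i)$, and all splittings at levels in $(\lambda_{i+1},\lambda_i)$ coincide. Call this splitting $(U^i,\pi^i)$. For each $p$, Steps 1–3 can be carried out at levels in this gap arbitrarily close to $\lambda_{i+1}$. This proves assertions 1 and 2, and uniqueness.

If $\pi^ix\ne0$, then (1) and the finite-dimensional Oseledets theorem show that the growth rate of $x$ exists and is at least $\lambda_i$. If $\pi^{i-1}x=0$, then (1) bounds the upper growth rate by $\lambda_i$. This proves assertion 3.

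For assertion 4, let $(x_j)$ be unit vectors with dense span in $X$. Every $x\in\mathcal X_0$ is a limit in probability of finite combinations of the $x_j$ with $\mathcal F_0$-measurable coefficients. Apply this and (1) to a basis of $U^i$. It follows that the $\pi^ix_j$ span $U^i$ a.s.

Let $\gamma_j$ be standard Gaussian variables independent of each other and of $\omega$. For a.e. $\omega$, the vector $\pi^i\sum_j2^{-j}\gamma_jx_j$ is a nondegenerate Gaussian vector in $U^i(\omega)$. Take $d_i$ independent copies and use Fubini's theorem. ∎

## 5. Finite-dimensional families

A *family at time $k$* is an $\mathcal F_k$-measurable random element $g$ of $C^\infty(\mathbb R^m;X)$. Write $\|g\|_j$ for its $C^j$ norm on the closed unit ball $\mathbb B$.

**Lemma 6.** Assume (H3). If $g$ is a family at time $k$, then $z\mapsto F_k(g(z))$ has a version $F_kg$ that is a family at time $k+1$. Its derivatives obey the chain rule, and $(F_kg)(z)=F_k(g(z))$ also holds for $\mathcal F_k$-measurable $z$.

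For each $m,j$ there are a constant $\Gamma$ and a tempered $M$ such that, for $-n\le k\le l\le n$ and families $g,g'$ at time $k$,
$$\|F_{l,k}g\|_j\le M\zeta e^{\Gamma n}(1+\|g\|_{j+1})^{j+1},\qquad\int_{\mathbb B}|F_{l,k}g-F_{l,k}g'|\le M\zeta e^{\Gamma n}\|g-g'\|_0 .\tag{5}$$
If $l=k+1$, then $Me^{\Gamma n}$ can be replaced by $M_k$.

*Proof.* Conditionally on $\mathcal F_k$, the map $z\mapsto F_k(g(z))$ is smooth into every $L^p$. Fubini's theorem and the embedding $W^{j+1,m+1}\subset C^j$ on balls, valid for Banach-valued functions, give a smooth version. Independence gives the substitution rule.

Put $p=(j+1)(m+1)$ and
$$[g](z)=1+|g(z)|+\sum_{1\le|\alpha|\le j+1}|\partial^\alpha g(z)|^{1/|\alpha|}.$$
The chain rule, (H3) and Jensen's inequality give, for a constant $c\ge1$,
$$\mathbb E\big([F_kg](z)^p\mid\mathcal F_k\big)\le\big(cK_p(Y_k)[g](z)\big)^p.$$
Set $\Lambda=\prod_{k\le t<l}cK_p(Y_t)$. By iteration, $[F_{l,k}g](z)/(\Lambda[g](z))$ has $p$-th moment at most $1$. Integrating in $z$ and using the same embedding gives
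$$\|F_{l,k}g\|_j\le C\zeta\Lambda^{j+1}(1+\|g\|_{j+1})^{j+1}.$$
Birkhoff's theorem and (T2), for $\theta$ and $\theta^{-1}$, give $\Lambda^{j+1}\le Me^{\Gamma n}$. The second bound in (5) follows in the same way from the conditional Lipschitz bound for $F_k$. ∎

The lemma also applies to $A$ in place of $F$. The remainder $R_k=F_k-A_k$ satisfies, for $x,x'\in\mathcal X_k$ and every $p\ge2$,
$$|R_k(x)-R_k(x')|\le K_p(Y_k)\,\zeta\,(|x|+|x'|)\,|x-x'|.\tag{6}$$

## 6. Proof of Theorem 2

Write $U=U^i$ and $\pi=\pi^i$. We may assume $V\supset U$. Otherwise, enlarge $V$ and intersect the resulting manifold with $V$; the intersection is transversal because $\pi V=U$.

Then $V=S\oplus U$, where $S=\ker(\pi|V)$. Identify $V$ with $\mathbb R^m$ by a frame. In this section $C$ denotes a finite random constant. Put
$$x_n(z)=F_{n,0}(z),\qquad r_k(z)=R_{k-1}(x_{k-1}(z)),$$
so that
$$x_n(z)=\Phi_{n,0}z+\sum_{k=1}^n\Phi_{n,k}r_k(z).\tag{7}$$

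**Step 1: the Green function.** Fix $b\in(a,\lambda_i)$. For $x\in\mathcal X_k$ put
$$G_{n,k}x=\begin{cases}\Phi_{n,k}x-\Phi_{n,k}\pi_kx,&n\ge k,\\-(\Phi_{k,n}|U_n)^{-1}\pi_kx,&0\le n<k.\end{cases}$$
Give sequences $(y_n)_{n\ge0}$ the norm
$$\|y\|_{(k)}=\sum_n\max\big(e^{-a(n-k)},e^{-b(n-k)}\big)|y_n| .$$
Use (1) with an exponent below $a$, and (T4) with an exponent above $b$. For every $p$, with $M$ depending on $p$, this gives
$$\|G_{\cdot,k}x\|_{(k)}\le M_k\zeta|x|.\tag{8}$$

Let $\gamma_k(z)=G_{\cdot,k}r_k(z)$. By (8), the map $\gamma_k/(M_k(1+\|r_k\|_4))$ is $C^3$ from $\mathbb B$ into $L^{m+1}(\Omega)$, with bounds independent of $k$. Sobolev embedding gives a $C^2$ version. By (5) and (T3), there is a constant $\Gamma$ with
$$\|x_k\|_2+\|\gamma_k\|_2\le Ce^{\Gamma k}.\tag{9}$$
Also $\gamma_k(0)=0$ and $D\gamma_k(0)=0$.

**Step 2: an estimate for all pairs at once.** The points of $W^s$ depend on the future, so they cannot be substituted into (6). Put $\eta=|a|/2$. We claim that a.s., for all $k\ge1$ and **all** $z,z'\in\mathbb B$,
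$$\|\gamma_k(z)-\gamma_k(z')\|_{(k)}\le Ce^{\eta k}\beta_k(z,z')+Ce^{(a-1)k}|z-z'|,\tag{10}$$
where
$$\beta_k(z,z')=\big(|x_{k-1}(z)|+|x_{k-1}(z')|\big)\,|x_{k-1}(z)-x_{k-1}(z')| .$$

Divide the left side of (10) and $\beta_k$ by the Euclidean distance $|z-z'|$. Write the differences as integrals of derivatives. By (9), both quotients are $Ce^{2\Gamma k}$-Lipschitz functions of the triple
$$\big(z,\ z',\ (z-z')/|z-z'|\big).$$
Put $\Gamma_1=2\Gamma+\eta+1-a$. Choose a deterministic $e^{-\Gamma_1k}$-net $\mathcal N_k$ in the set of these triples, with $O(e^{3m\Gamma_1k})$ elements.

At each point of the net, (6) and (8) bound the left side of (10) by $M_k\zeta\zeta'\beta_k$. The maximum of $\zeta\zeta'$ over the net has $L^{p/2}$ norm at most $|\mathcal N_k|^{2/p}$.

Neither $\Gamma$ nor $G_{n,k}$ depends on the $p$ used here, so we may take $p>6m\Gamma_1/\eta$. By (T3), the left side is then at most $Ce^{\eta k}\beta_k$ on the net. Approximation by net points gives (10).

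**Step 3: a finite-time Lyapunov–Perron estimate.** Write $s=z-\pi z$ and
$$\psi_N(z)=\pi z+\sum_{k=1}^N(\Phi_{k,0}|U)^{-1}\pi_kr_k(z).$$
This map is $C^2$, because $\pi_kr_k=r_k-G_{k,k}r_k$. For $n\le N$, (7) becomes
$$x_n(z)=\Phi_{n,0}s+\Phi_{n,0}\psi_N(z)+\sum_{k=1}^NG_{n,k}r_k(z).\tag{11}$$
By continuity, (11) holds simultaneously for all $z\in\mathbb B$. Applying (1) to a basis of $V$ gives a random $C_0$ with $|\Phi_{n,0}s|\le C_0e^{an}|s|$ on $S$.

Let
$$O_N=\{z:|x_n(z)|<\delta e^{an}\text{ for }0\le n\le N\},$$
with $\delta\le1$ so small that $O_N\subset\mathbb B$. For $z,z'\in\overline{O_N}$, $c\in[a,b]$ and $u\in U$, put
$$\Delta_c=\max_{n\le N}e^{-cn}|x_n(z)-x_n(z')|,\qquad|u|_{c,N}=\max_{n\le N}e^{-cn}|\Phi_{n,0}u| .$$
By (10),
$$e^{-ck}\|\gamma_k(z)-\gamma_k(z')\|_{(k)}\le C(e^{ak/2}+e^{-k})\Delta_c\qquad(k\le N).$$
Choose $k_0$ so that the terms with $k>k_0$ sum to at most $\Delta_c/4$. Since $D\gamma_k(0)=0$, the terms with $k\le k_0$ also sum to at most $\Delta_c/4$ once $\delta$ is small. Both choices are independent of $N$ and $c$. Now (11) gives
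$$\Big|\Delta_c-|\psi_N(z)-\psi_N(z')|_{c,N}\Big|\le C_0|s-s'|+\tfrac12\Delta_c .\tag{12}$$
The proof used only the non-strict bounds on $x_n(z)$ and $x_n(z')$. So (12) also holds for $z,z'\in W^s$.

**Step 4: a Lipschitz graph.** For $z,z'\in W^s$ we have $\Delta_a\le2\delta$ for all $N$. By (12),
$$|\Phi_{N,0}(\psi_N(z)-\psi_N(z'))|=O(e^{aN}).$$
By (T4), it follows that $|\psi_N(z)-\psi_N(z')|_{c,N}\to0$ for $c\in(a,b]$. Let $N\to\infty$ in (12), and then $c\downarrow a$. We obtain
$$\sup_ne^{-an}|x_n(z)-x_n(z')|\le2C_0|s-s'|.\tag{13}$$

For existence, give $S\times U$ the norm $2C_0|s|+2|u|_{a,N}$. By (12), the continuous map $z\mapsto(s,\psi_N(z))$ is injective on the bounded open set $O_N$. It sends $0$ to $0$, and it sends $\partial O_N$ outside the open $\delta$-ball.

By invariance of domain, the image of $O_N$ meets that ball in a nonempty set that is both open and relatively closed. The image therefore contains the ball.

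Hence every $s$ with $2C_0|s|<\delta$ is the $S$-component of a point of $O_N$, for each $N$. By compactness, it is the $S$-component of a point of $W^s$. By (13), over these $s$ the set $W^s$ is the graph of a Lipschitz map $h$ into $U$.

**Step 5: differentiability.** Let $z$ lie on this graph. By (13), $z\in O_N$ for every $N$. Define the linear space
$$T_z=\{v\in V:\ \sup_ne^{-an}|Dx_n(z)v|<\infty\}.$$
Divide (12) by $|z-z'|$ and let $z'\to z$ in the direction $v$. The argument for (13) then gives $|v|\le2C_0|v-\pi v|$ on $T_z$.

By (13), $T_z$ contains every limit of unit secants of $W^s$ whose two endpoints tend to $z$. Thus $T_z$ is the graph of a linear map defined on all of $S$, and this map is the strict derivative of $h$. A map that is strictly differentiable at every point of an open set is $C^1$. Finally, $T_0=S$.

**Step 6: proof of (2).** Here $\pi=0$. For $x\in X$ let $m_n=\max_{k\le n}e^{-ak}|F_{k,0}(x)|$. Insert (1) and (6), with $p=2$, into (7). This gives
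$$m_n\le Z(|x|+m_{n-1}^2),\qquad Z=1+M\zeta,$$
where $M$ does not depend on $x$. On $\{4Z^2|x|\le1\}$, induction gives $m_n\le2Z|x|$ for all $n$. The laws of $Z$ are tight uniformly in $x$, which proves (2). ∎

## 7. Proof of Theorem 3

We first solve the invariance equation to a high order $q$, as in the parameterization method [CFL]. The error will then be small enough to outweigh the exponential losses in (5).

Let $d=d_i$, and let $(I,\ell)$ be a frame of $U^i$. Put $\Pi=1-I\ell$ and $B=\ell_1A_0I$. On $\mathcal X_0$ we have $\Pi_1A_0\Pi_0=\Pi_1A_0$. Fix $b\in(0,\lambda_i)$. By (1), for $a>0$ and $x\in\mathcal X_k$,
$$\sup_{n\ge k}e^{-a(n-k)}|\Pi_n\Phi_{n,k}x|\le M_k\zeta|x|.\tag{14}$$

**Step 1: a formal solution.** We construct polynomials $\Psi=\sum_{j=1}^q\Psi^j:\mathbb R^d\to X$ and $f=\sum_{j=1}^qf^j:\mathbb R^d\to\mathbb R^d$ such that
$$F_0\Psi_0-\Psi_1\circ f_0=O(|u|^{q+1}).\tag{15}$$
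Here $\Psi^j$ and $f^j$ are homogeneous of degree $j$ with tempered coefficients. The polynomial $\Psi$ is $\mathcal F_0$-measurable and $f$ is $\mathcal F_1$-measurable.

Start with $\Psi^1=I$ and $f^1=B$. In degree $j\ge2$, (15) reads
$$A_0\Psi^j_0+E_0=\Psi^j_1\circ B_0+I_1f^j_0 .$$
Operators act on the coefficients of polynomials. The term $E_0$ is determined by the lower degrees. It is $\mathcal F_1$-measurable, and tempered by (H3). Set
$$\Psi_0^j=\sum_{k<0}(\Pi_0\Phi_{0,k+1}E_k)\circ B_{0,k}^{-1},\qquad f_0^j=\ell_1(A_0\Psi_0^j+E_0).$$
By (14) with $a<b$, (T3) and (T4), the series converges to a tempered $\mathcal F_0$-measurable polynomial. Shifting it gives $\Psi_1^j\circ B_0=\Pi_1(A_0\Psi_0^j+E_0)$. This is the required equation.

**Step 2: backward orbits of $f$.** Extend $f_k$ to $\mathbb C^d$. By the inverse function theorem, it has a holomorphic local inverse on a ball of radius $1/M_k$, with
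$$|f_k^{-1}(u)-B_k^{-1}u|\le M_k|u|^2 .$$
Let $S_n=f_{-n}^{-1}\circ\cdots\circ f_{-1}^{-1}$. As long as these compositions are defined, variation of constants and (T4) give
$$e^{bn}|S_nu|\le M|u|+M\sum_{k<n}e^{-bk/2}\big(e^{bk}|S_ku|\big)^2 .$$
Take $M$ large enough that $f_{-k-1}^{-1}$ is also defined on the ball of radius $e^{-bk/2}/M$, for all $k\ge0$. Only the $f_k$ with $k<0$ occur, so $M$ can be chosen $\mathcal F_0$-measurable.

Put $r=cM^{-2}$ with $c>0$ small. By induction, all $S_n$ are defined on $\{|u|<2r\}$ and satisfy
$$|S_nu|\le2M|u|e^{-bn}\le e^{-bn}.$$
Cauchy's estimates bound the $C^2$ norm of $S_n$ on $\{|u|\le r\}$ by $Me^{-bn}$, with a new $M$.

**Step 3: convergence.** Define the $\mathcal F_0$-measurable maps
$$\Theta^{(n)}=(F_{0,-n}\Psi_{-n})\circ S_n .$$
Consider the following two families at time $-n$:
$$g(z)=(F_{-n-1}\Psi_{-n-1})(e^{-bn/2}z),\qquad g'(z)=\Psi_{-n}\big(f_{-n-1}(e^{-bn/2}z)\big).$$
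Then
$$\Theta^{(n+1)}-\Theta^{(n)}=(F_{0,-n}g-F_{0,-n}g')\circ(e^{bn/2}S_{n+1}).$$
The one-step bound of Lemma 6, (15) and Taylor's formula give
$$\|g\|_4+\|g'\|_4\le Me^n,\qquad\|g-g'\|_0\le Me^{n-bqn/2}.$$
Now apply (5), (T3) and the Gagliardo–Nirenberg inequality
$$\|h\|_2\le C\|h\|_{L^1(\mathbb B)}^{\vartheta}\|h\|_3^{1-\vartheta},\qquad\vartheta=1/(d+3).$$
We obtain
$$\|\Theta^{(n+1)}-\Theta^{(n)}\|_{C^2(|u|\le r)}\le Me^{(\Gamma'-\vartheta bq/2)n}.$$
The constant $\Gamma'$ **does not depend on $q$**, since the multi-step bound (5) was used only with $j=3$. Fix $q$ so large that the exponent is negative.

Then $\Theta^{(n)}$ converges in $C^2$ to a map $\Theta$ with tempered $C^2$ norm. Each $\Theta^{(n)}$ vanishes at $0$ and has derivative $I$ there, so the same holds for $\Theta$. After shrinking $r$, keeping $1/r$ tempered, $\Theta$ is an embedding.

Choose $r'\le r$, with $1/r'$ tempered, so that $|u|<r'$ implies $|f_0(u)|<r_1$ and $f_0^{-1}(f_0(u))=u$. For $\mathcal F_0$-measurable $u$, the substitution rule gives, on $\{|u|<r'\}$,
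$$F_0(\Theta_0^{(n)}(u))=(F_{1,-n}\Psi_{-n})(S_nu)=\Theta_1^{(n+1)}(f_0(u)).$$
Letting $n\to\infty$ proves assertion 1. Assertion 2 holds with $u_{-n}=S_nu_0$.

**Step 4: the converse.** In a neighbourhood of $0$ whose radius has tempered reciprocal, $W^u$ is an $\mathcal F_0$-measurable graph $\{Iv+h(v)\}$. Here $h(v)\in\ker\ell$ and $\|Dh(v)\|\le M|v|$. Put
$$e_k=\Pi_ky_k-h_k(\ell_ky_k)$$
when this is defined, and $e_k=0$ otherwise. Then $e_k\in\mathcal X_k$.

Work on the event that $|y_k|=O(e^{ck})$ as $k\to-\infty$, for a fixed rational $c>0$. For very negative $k$, the point $y_k-e_k$ lies on the graph at time $k$. By assertion 1, $F_k(y_k-e_k)$ lies on the graph at time $k+1$.

Put $v_k=y_{k+1}-F_k(y_k-e_k)$. By (6), (T3) and the bound on $Dh$,
$$|v_k-A_ke_k|+|e_{k+1}-\Pi_{k+1}v_k|\le e^{ck+o(|k|)}|e_k| .$$
So $\rho_{k+1}=e_{k+1}-\Pi_{k+1}A_ke_k$ satisfies a bound of the same form. Iterating,
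$$e_k=\Pi_k\Phi_{k,l}e_l+\sum_{l<j\le k}\Pi_k\Phi_{k,j}\rho_j .$$
Use (14) with $0<a<c$. The first term tends to $0$ as $l\to-\infty$. The finite number $m_k=\sup_{j\le k}e^{-aj}|e_j|$ therefore satisfies
$$m_k\le m_k\sum_{j\le k}e^{cj+o(|j|)}.$$
Hence $m_k=0$ for very negative $k$, which is assertion 3. ∎

## 8. Proof of Theorem 4

Well-posedness of (a)–(d) is classical. Ergodicity of $\mu$ implies ergodicity of the stationary process of states and noise increments [Ki, Chapter I]. It remains to check (H1)–(H3).

In this section, $\|v\|_p$ denotes the following norm on adapted processes on $[0,1]$:

* in (a) and (b), $\big\|\sup_t|v(t)|\big\|_{L^p(\Omega)}$;
* in (c), $\sup_{t,x}\|v(t,x)\|_{L^p(\Omega)}$;
* in (d), the norm of $L^p(\Omega;C_tL^2\cap L^2_tH^1)$.

A forcing $g\,dt+h\,dW$ is measured in the corresponding norms in (a)–(c). In (d), we measure $g$ in $L^p(\Omega;L_t^2H^{-1})$ and $h$ in $L^p(\Omega;L_t^\infty\mathrm{HS})$. It suffices to consider large $p$.

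**A linear estimate.** Let $u,u'$ be the solutions from $x,x'$. Linearize the equation, averaging the derivatives of the coefficients over the segment from $u$ to $u'$, and add the forcing. We claim that the solution $v$ satisfies
$$\|v\|_p+\|v(1)\|_{L^p(\Omega;X)}\le C_p\big(|v(0)|+\|g\|_{2p}+\|h\|_{2p}\big),\tag{16}$$
with an extra factor $e^{|x|^2+|x'|^2}$ in (d).

In (a) and (b), the linearized coefficients are bounded. So (16) follows from Gronwall's lemma and the Burkholder–Davis–Gundy (BDG) inequality, or its version for stochastic convolutions [DZ].

In (c), consider the stochastic convolution of an adapted integrand $\phi$. The BDG and Minkowski inequalities bound its squared $L^p(\Omega)$ norm at $(t,x)$ by
$$C\int_0^t(t-s)^{-1/2}\sup_y\|\phi(s,y)\|_{L^p(\Omega)}^2\,ds .$$
They bound the squared norm of its increment between $x$ and $x'$ by $C|x-x'|\,\|\phi\|_p^2$. The singular Gronwall lemma and Kolmogorov's criterion give (16), even with $C^{1/4}$ in place of $X$ at time $1$.

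In (d), write $\mathcal B(v,w)=\mathcal Kv\cdot\nabla w$ and $\bar u=(u+u')/2$. We use the standard vorticity estimates, as in [HM]. We have $\langle\mathcal B(\bar u,v),v\rangle=0$ and
$$|\langle\mathcal B(v,\bar u),v\rangle|\le C|\bar u|_{H^1}|v|^{3/2}|v|_{H^1}^{1/2}\le\tfrac\nu4|v|_{H^1}^2+C|\bar u|_{H^1}^{4/3}|v|^2 .$$
Since $\sigma$ is bounded, Itô's formula for $|u|^2$ and the exponential supermartingale give, for some $\eta>0$,
$$\mathbb E\exp\Big(\eta\int_0^1|u|_{H^1}^2\,dt\Big)\le Ce^{|x|^2}.$$
Put $\mathcal E_t=\exp\big(C\int_0^t|\bar u|_{H^1}^{4/3}ds\big)$. Because $4/3<2$, every $L^p(\Omega)$ norm of $\mathcal E_1$ is at most $C_pe^{|x|^2+|x'|^2}$. Apply Itô's formula, BDG and Gronwall's lemma to $|\mathcal E_t^{-1}v|^2$. Removing the weight by Hölder's inequality proves (16).

**Smoothness.** By (16), the solution is locally Lipschitz in $x$ in every norm $\|\cdot\|_p$.

Define $u^{(j)}(x)$ by differentiating the equation formally $j$ times. It solves the linearized equation, with a forcing that is multilinear in the lower derivatives. Hölder's inequality and (16) bound it in every norm, by induction on $j$. In (d) we also use $|\mathcal B(v,w)|_{H^{-1}}\le C|v||w|_{H^1}$.

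The same induction gives $u^{(j)}(x+z)-u^{(j)}(x)=O(|z|)$. By Taylor's formula, the remainder
$$u^{(j)}(x+z)-u^{(j)}(x)-u^{(j+1)}(x)z$$
then solves the linearized equation with zero initial value and forcing $O(|z|^2)$ in every norm. By (16), the remainder is $O(|z|^2)$.

Thus $\varphi:X\to L^p$ is $C^\infty$. Its derivatives are bounded by constants in (a)–(c), and by $\exp(C_{p,j}(1+|x|^2))$ in (d).

In (a)–(c), take $F(y,x)=\varphi(y+x)-\varphi(y)$ and constant $K_p$. In (d), take
$$F(y,x)=\varphi(y+\chi(x))-\varphi(y),\qquad K_p(y)=e^{C_p(1+|y|^2)},$$
where $\chi$ is a bounded smooth radial cutoff equal to the identity on the unit ball. The energy inequality gives $\int|y|^2d\mu<\infty$, so $\log K_p(Y_0)$ is integrable. This proves (H1) and (H3).

**Compactness.** In (a) and (c), Kolmogorov's criterion gives
$$\|A(y)x\|_{L^p(\Omega;C^{1/4})}\le C_p|x| .$$
Piecewise linear interpolation, respectively Fejér summation, gives finite-rank operators $P$ with $\|1-P\|_{C^{1/4}\to C}$ arbitrarily small. This proves (H2) in these cases.

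In (b) and (d), take finite-rank orthogonal projections $P_N\uparrow1$ and put $Q_N=1-P_N$. In (d), let $\mathsf A=\nu\Delta$. Compactness gives $\|Q_Ne^{t\mathsf A}\|\to0$ for each $t>0$.

In the mild formula for $Q_NA(y)x$, all terms except those containing $\mathcal B$ have $L^p$ norm at most
$$C_p\Big(\|Q_Ne^{\mathsf A}\|+\Big(\int_0^1\|Q_Ne^{t\mathsf A}\|^2dt\Big)^{1/2}\Big)K_p(y)|x| .$$
The factor in parentheses tends to $0$.

For the terms containing $\mathcal B$, use $|\mathcal B(v,w)|_{H^{-3/2}}\le C|v||w|$. After enlarging $K_p$, they are bounded by
$$K_p(y)|x|\int_0^1\|Q_Ne^{t\mathsf A}\|_{H^{-3/2}\to L^2}\,dt .$$
The integrand tends to $0$ and is at most $Ct^{-3/4}$. Dominated convergence proves (H2). ∎

## 9. Proof of Theorem 5

**Continuous time.** Theorem 1 gives a limit $\lambda$, possibly random, along the integers. For every bounded stopping time $\tau$,
$$\mathbb E\Big(\sup_{t\le1}|u(\tau+t)|\ \Big|\ \mathcal F_\tau\Big)\le C|u(\tau)| .$$
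With $\tau=n$, the Borel–Cantelli lemma gives $\limsup t^{-1}\log|u(t)|\le\lambda$.

For rational $c$, take $\tau_n=\inf\{t\ge n:|u(t)|\le e^{cn}\}\wedge(n+1)$. The same lemma gives $|u(n+1)|\le n^2|u(\tau_n)|$ for large $n$. On $\{c<\lambda\}$, this forces $\inf_{[n,n+1]}|u|>e^{cn}$ for large $n$. So the limit exists in continuous time.

**The rate is deterministic.** Let $E=\{\lambda\le\lambda_{i+1}\}$, viewed as a set of noise paths. Let $h$ be a Cameron–Martin path whose derivative is bounded and vanishes after an integer time $N$.

The solution $u^s$ driven by $W+sh$ solves the equation with the additional drift $s\sigma(u^s)\dot h$. Put $c_0=u$. For $j\ge1$, let $c_j$ solve the original equation with zero initial value and additional drift $\sigma(c_{j-1})\dot h$. For $t\le N$, BDG and Gronwall's lemma give
$$\mathbb E\sup_{t'\le t}|c_j(t')|^4\le C\int_0^t\mathbb E|c_{j-1}(t')|^4\,dt' .$$
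Hence $\mathbb E\sup_{t\le N}|c_j(t)|^4\le C^{j+1}/j!$. By uniqueness, $u^s=\sum_js^jc_j$.

By (1), the series $H(s)=\sum_js^j\pi^i_Nc_j(N)$ a.s. has infinite radius of convergence, and $H(s)=\pi_N^iu^s(N)$ a.s. for each $s$. After time $N$, the process $u^s$ solves the original equation. Theorem 1 therefore gives, for each $s$,
$$1_E(W+sh)=1_{\{H(s)=0\}}\quad\text{a.s.}$$
An entire function either vanishes identically or has only isolated zeros. By Fubini's theorem, a.s. the function $s\mapsto1_E(W+sh)$ is constant outside a Lebesgue null set.

Choose an orthonormal basis of the Cameron–Martin space consisting of such paths $h$. Then $1_E$ does not depend, up to null sets, on any one of the corresponding independent Gaussian coordinates of $W$. Kolmogorov's zero–one law gives $\mathbb P(E)\in\{0,1\}$. This holds for every $i$, so $\lambda$ is deterministic.

Finally,
$$\{x:\lambda(x)\le\lambda_{i+1}\}=\{x:\pi^ix=0\text{ a.s.}\}.$$
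This is a closed subspace by (1), and it is proper by Theorem 1(4). It is invariant because the Markov property gives $\lambda(u(t))=\lambda(x)$ a.s. ∎
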